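\documentclass[reqno]{amsproc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\nS}{\nabla^{\Sigma}}

\begin{document}
\title[Michael--Simon inequalities under a Ricci bound]{Michael--Simon
inequalities with every exponent $p>1$ for hypersurfaces under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $L^p$ Michael--Simon inequality, for all $1<p<n$, on every immersed
hypersurface of an $(n+1)$-manifold with nonnegative Ricci curvature and Euclidean
volume growth. A version with a lower order term holds on noncollapsed manifolds with
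Ricci curvature bounded below. Under a Ricci bound alone the inequality was previously
available only for $p\ge2$. We also show that it forces Euclidean volume growth when
$p<7$, and that it fails in codimension two. The endpoint $p=1$ is left open.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold of dimension $n+1\ge3$, let
$\iota:\Sigma\to M$ be a smoothly immersed hypersurface with area measure $\sigma$ and
mean curvature $H$, and consider the Michael--Simon inequality
\begin{equation}\label{MS}
\Big(\int_\Sigma|f|^{\frac{np}{n-p}}d\sigma\Big)^{\frac{n-p}{n}}
\le C\int_\Sigma\Big(|\nS f|^p+(|H|^p+\kappa^p)|f|^p\Big)d\sigma
\end{equation}
for compactly supported Lipschitz functions $f$ on $\Sigma$. Here $1\le p<n$,
$\kappa\ge0$, and $C$ is required to be independent of $\Sigma$. The hypersurface has
no boundary, but it need not be complete, embedded or two-sided. Replacing $f$ by a
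power of $|f|$ shows that \eqref{MS} becomes stronger as $p$ decreases.

We write $d$, $\mu$ and $B(x,r)$ for the distance, the volume and the open balls of
$M$. For $U\subset M$, the symbol $\Sigma\cap U$ means $\iota^{-1}(U)$. Our only
hypothesis on $M$ is that, for some $v>0$,
\begin{equation}\label{hyp}
\Ric\ge-n\kappa^2,\qquad
\mu(B(x,r))\ge vr^{n+1}\quad\text{whenever $x\in M$ and $\kappa r\le1$}.
\end{equation}
For $\kappa=0$ this means nonnegative Ricci curvature and Euclidean volume growth.

Condition \eqref{hyp} gives the Sobolev inequalities on $M$ itself. The problem is
whether they pass to all hypersurfaces of $M$. The classical proofs of \eqref{MS} trace
the Hessian of a distance function over $T\Sigma$, and a Ricci bound controls only the
trace over $TM$.

One step of our proof uses test functions like those in the method of Sun and Xu \cite{SX}, which refines
\cite{GS}. They test the inequality $\Delta_mu+u^p|\nabla u|^q\le0$ against
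$u^{-a}\varphi^b$ and choose the exponents so that H\"older's inequality absorbs every
term containing $u$. What remains depends only on volume, and no Hessian comparison is
needed. We observe that the potential $F$ of a positive density $g$ on $\Sigma$
satisfies, for every $m>2$, an inequality of the same kind:
\begin{equation}\label{quasi}
\Delta_mF+c\,g\,|\nabla F|^{m-2}\sigma\le C|D|\,|\nabla F|^{m-2},
\end{equation}
where $D$ is the Hessian of $F$ away from $\Sigma$. We test it with three choices of
$(m,a)$, in one of which $m\to\infty$ as $p\to1$. Our main result is the following theorem.

\begin{theorem}\label{main}
Let $M$ satisfy \eqref{hyp}, and let $\Sigma$ be an immersed hypersurface.
\begin{enumerate}
\item[\textbf{(I)}] For every $1<p<n$, inequality \eqref{MS} holds with $C=C(n,p,v)$.
\item[\textbf{(II)}] Let $\kappa R\le1$, and suppose that $\Sigma$ is properly immersed
in $B(x,R)$ with $|H|\le1/R$. Then, for every $\varepsilon>0$ and $0<r\le R$,
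\[
\sigma(\Sigma\cap B(x,r))\le C(n,\varepsilon,v)\Big(\frac rR\Big)^{n-\varepsilon}
\sigma(\Sigma\cap B(x,R)).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Some comments on the scope of Theorem \ref{main} are in order.
\begin{enumerate}
\item[(i)] No bound on sectional curvature or injectivity radius is assumed for $M$.
No bound on area, multiplicity or index is assumed for $\Sigma$.
\item[(ii)] Part \textbf{(II)} is a substitute for the monotonicity formula. We do not
know whether $\varepsilon$ can be removed.
\item[(iii)] We do not prove \eqref{MS} for $p=1$. Remark \ref{where} indicates where
$p>1$ is used.
\end{enumerate}
\end{remark}

Taking $f=1$ gives inequalities of Willmore type.

\begin{corollary}
If $M$ satisfies \eqref{hyp} with $\kappa=0$ and $1<p<n$, then every closed immersed
hypersurface satisfies
\[
\int_\Sigma|H|^pd\sigma\ge c(n,p,v)\,\sigma(\Sigma)^{1-\frac pn}.
\]
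\end{corollary}

We now describe the earlier work. In Euclidean space, \eqref{MS} with $p=1$ is due to
Allard \cite{Al} and Michael--Simon \cite{MS}. Hoffman--Spruck \cite{HS} obtained a
Riemannian version under an upper bound on sectional curvature and a lower bound on the
injectivity radius.

Brendle \cite{Br} proved the case $p=1$ for nonnegative sectional curvature and
Euclidean volume growth. Impera--Rimoldi--Veronelli \cite{IRV} gave versions that keep
this curvature condition and assume only noncollapsing. Ma--Wu \cite{MW} and Wang
\cite{Wa} replaced sectional curvature by an intermediate Ricci curvature, and
Kwong--Lee--Ricci \cite{KLR} showed that $\Ric_{n-1}\ge0$ suffices for $n$-dimensional
submanifolds of any codimension. In our setting the ordinary Ricci curvature is
$\Ric_n$, so these results do not apply.

Under a Ricci bound alone, Choi--Wang \cite{CW} estimated the first eigenvalue of a
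closed embedded minimal hypersurface, and Ding \cite{Di} proved Sobolev inequalities on
minimal graphs over noncollapsed manifolds. The closest result to ours is the recent
theorem of Deng \cite{De}, an $L^2$ Michael--Simon inequality for closed hypersurfaces
when $\Ric\ge0$ and the volume growth is Euclidean. Exponents $p\ge2$ follow from
$p=2$, so the main new content of Theorem \ref{main} \textbf{(I)} is the range
$1<p<2$. For surfaces in three-manifolds this is the whole range. No result of
\cite{De} is used below.

Besides \eqref{quasi}, the proof relies on three ideas from elsewhere. From \cite{CW}
we take the cancellation of the second fundamental form when Reilly's formula is
applied on both sides of a hypersurface. From Cheeger--Colding \cite{CC} we take the
approximation of $d^2/2$ on balls that are almost volume cones. The counting of scales
that are not almost conical follows Cheeger--Naber \cite{CN}.

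Our second theorem shows that the restrictions on volume and codimension are needed.

\begin{theorem}\label{sharp}
Let $n\ge2$ and $\kappa=0$.
\begin{enumerate}
\item[\textbf{(A)}] Let $M$ be noncompact with $\Ric\ge0$, and let
$1\le p<\min\{n,7\}$. If \eqref{MS} holds with one constant on all embedded
hypersurfaces, then $M$ has Euclidean volume growth.
\item[\textbf{(B)}] There is a complete Ricci-flat $(n+2)$-manifold with Euclidean
volume growth that contains a totally geodesic $n$-dimensional submanifold on which
\eqref{MS} fails for every $1\le p<n$.
\end{enumerate}
\end{theorem}

Thus, for noncompact $M$ with $\Ric\ge0$ and $1<p<\min\{n,7\}$, inequality \eqref{MS}
with $\kappa=0$ is equivalent to Euclidean volume growth.

\smallskip
\emph{\textbf{Notations.} Positive constants $C,c$ depend only on $n,p,v$ unless other
arguments are displayed, and may change from line to line. If $B=B(x,r)$, then
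$tB=B(x,tr)$. The conjugate exponent of $p$ is $p'$.}

\section{Sobolev inequalities}

In this section $M$ satisfies \eqref{hyp}, $1<p<n$, and
\[
\alpha=\frac1{4p'},\qquad b=2n+2 .
\]
Multiplying distances by $\lambda$ preserves \eqref{hyp} and replaces $\kappa$ by
$\kappa/\lambda$. Let $I$ be the metric tensor and put $\Ric_+=\Ric+2n\kappa^2I$. Then
$\Ric_+\ge0$ and $|\Ric(X,Y)|^2\le\Ric_+(X,X)\Ric_+(Y,Y)$.

We use the following standard facts, the last three for $\kappa\le1$.
\begin{enumerate}
\item[(F1)] Let $\mathcal R(x,r)$ be $\mu(B(x,r))$ divided by the volume of an $r$-ball
in the simply connected space form of curvature $-\kappa^2$. Then $0<\mathcal R\le1$,
and $\mathcal R$ is nonincreasing in $r$ (Bishop--Gromov).
\item[(F2)] If $B$ has radius in $[1,20]$ and $s\in\{2,4\}$, then
$\|\psi-\psi_B\|_{L^{s(n+1)/n}(B)}\le C\|\nabla\psi\|_{L^s(B)}$, where $\psi_B$ is the
mean of $\psi$ \cite{Bu,HK}.
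\item[(F3)] For $d=d(x,y)\le10$, the kernel $G$ of $(1-\Delta)^{-1}$ satisfies
$0<G\le Cd^{1-n}$ and $|\nabla_xG|\le Cd^{-n}$ \cite{LY,CY}.
\item[(F4)] There is a smooth $\psi:M\to[0,1]$, equal to $1$ on $B(x,3)$ and supported
in $B(x,4)$, with $|\Delta\psi|\le C$ \cite{CC}.
\end{enumerate}

\begin{definition}
A \emph{pair} $(\Sigma,f)$ consists of an immersed hypersurface and a compactly
supported Lipschitz function $f\ge0$ on it. It defines two measures on $M$:
\[
V(U)=\int_{\Sigma\cap U}f^pd\sigma,\qquad
W(U)=\int_{\Sigma\cap U}\big(|\nS f|+|H|f\big)^pd\sigma .
\]
\end{definition}

The main estimate is the following. It is essential that the constant $L$ enters $Q$
only through the term containing $\epsilon$.

\begin{lemma}\label{pot}
Let $\kappa\le1$ and $B_r=B(z,r)$. Let $\zeta\in C_c^\infty(B_1)$ satisfy
$0\le\zeta\le1$ and $|\nabla\zeta|\le A$. Suppose that a pair satisfies
\[
V(B_1)\le1,\qquad W(B_1)\le\epsilon^p,\qquad
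V(B(y,s)\cap B_1)\le Ls^{n-\alpha}\quad\text{for all $y\in M$, $s>0$}.
\]
Put $g=\zeta^bf^p$. Then, with $Q=C(A)+C(L)\epsilon$,
\begin{equation}\label{pot1}
\int_\Sigma g^{1+p'}d\sigma\le C(L)\,Q .
\end{equation}
Moreover, if $u$ is smooth on $B_4$ and $\Delta u=n+1$, then
\begin{equation}\label{pot2}
\Big|\int_\Sigma g\,(\tr_\Sigma\nabla^2u-n)\,d\sigma\Big|
\le Q\Big(\int_{B_3}\big(|\nabla^2u-I|^2+\Ric_+(\nabla u,\nabla u)\big)d\mu\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Only the part of $\Sigma$ over $\operatorname{supp}\zeta$ is used. There the
hypotheses, up to arbitrarily small errors, and the conclusions are stable under
smooth perturbations of $\iota$ and under approximation of $f$ in $C^0\cap W^{1,p}$.
(For very small $s$ the third hypothesis is automatic, since $f$ is bounded and
$\Sigma$ is smooth.) We may therefore assume that $f^p$ is smooth and that $\iota$ has
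normal crossings \cite[Ch.~III, \S3]{GG}.

\textbf{Step 1, the potential.} Let
\[
F(x)=\int_\Sigma G(x,\iota(y))\,g(y)\,d\sigma(y),\qquad\text{so that}\quad
-\Delta F+F=\iota_*(g\sigma).
\]
A single layer potential with smooth density is continuous and is smooth up to the
hypersurface from each side \cite[Ch.~7, \S11]{Ta}. Hence, near any point,
\begin{equation}\label{local}
F=F_0+\sum_i|t_i|\,a_i .
\end{equation}
Here $F_0$ and $a_i$ are smooth, $t_i$ is the signed distance to the $i$-th sheet
through the point, and $a_i=-g/2$ on that sheet.

Away from the sheets write $Z=\nabla F$ and $D=\nabla^2F$. Both are locally bounded,
and $\tr D=F$. Almost every point of $\Sigma$ lies on a single sheet. At such a point
choose a unit normal $\nu$, mark by $+$ the side toward which it points, and write the
one-sided limits of $Z$ as
\[
Z^\pm=\bar Z\mp\tfrac12g\,\nu .
\]
If $Y$ is piecewise $C^1$ and $\psi$ is Lipschitz with compact support, the divergence
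theorem gives
\begin{equation}\label{div}
\int_M\big(\psi\dv Y+\langle\nabla\psi,Y\rangle\big)d\mu
=\int_\Sigma\psi\,\langle Y^--Y^+,\nu\rangle\,d\sigma ,
\end{equation}
where $\dv Y$ is computed away from the sheets.

By (F1) and (F3),
\begin{equation}\label{crude}
F+|Z|\le C\ \text{ on }B_3\setminus B_2,\qquad \int_{B_3}(F+|Z|)\,d\mu\le C .
\end{equation}
On $B_3$ we also have $|Z|\le C\sum_{j\ge-2}I_j$, where
$I_j(x)=2^{jn}V(B(x,2^{-j})\cap B_1)$. Since $\|I_j\|_\infty\le L2^{j\alpha}$ and
$\|I_j\|_1\le C2^{-j}$, and since $\alpha<1/(2p')$, the norms $\|I_j\|_{2p'}$ decay
geometrically. Therefore
\begin{equation}\label{high}
\|Z\|_{L^{2p'}(B_3)}\le C(L).
\end{equation}
Fix a Lipschitz $\varphi:M\to[0,1]$ supported in $B_3$, with $\varphi=1$ on $B_2$ and
$|\nabla\varphi|\le2$. We shall estimate the finite quantity
\[
E=1+\int_M\varphi^2\big(|D|^2+\Ric_+(Z,Z)\big)d\mu .
\]

\textbf{Step 2, testing the quasilinear inequality.} Let $q=m-2>0$ and $Y=|Z|^qZ$.
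Then $|\dv Y|\le C(q)|D||Z|^q$. The derivative of
$t\mapsto|\bar Z+t\nu|^q\langle\bar Z+t\nu,\nu\rangle$ is at least $|\bar Z+t\nu|^q$, so
\[
\langle Y^--Y^+,\nu\rangle\ge\int_{-g/2}^{g/2}|\bar Z+t\nu|^qdt
\ge c(q)\,g\,(|\bar Z|+g)^q .
\]
This is the precise form of \eqref{quasi}. Take $\psi=(1+F)^{-a}\varphi^2$ in
\eqref{div}, with $a\ge0$. By \eqref{crude},
\begin{multline}\label{test}
a\int_M\frac{\varphi^2|Z|^{q+2}}{(1+F)^{a+1}}d\mu
+c(q)\int_\Sigma\frac{g\,(|\bar Z|+g)^q}{(1+F)^a}d\sigma\\
\le C(q)\int_M\frac{\varphi^2|D||Z|^q}{(1+F)^a}d\mu+C(q).
\end{multline}

First choose $q=2$ and $a=1$. By the Cauchy--Schwarz inequality and absorption,
$\int\varphi^2|Z|^4(1+F)^{-2}d\mu\le CE$. Thus $h=\sqrt{1+F}$ satisfies
$\|\nabla h\|_{L^4(B_2)}\le CE^{1/4}$. By (F2) and \eqref{crude}, also
$\|h\|_{L^{4(n+1)/n}(B_2)}\le CE^{1/4}$. Now $|Z|=2h|\nabla h|$, $F\le h^2$, and
$\frac14+\frac n{4(n+1)}=\frac1{2b'}$. Hence
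\begin{equation}\label{low}
\big\|F+|Z|\big\|_{L^{2b'}(B_3)}\le CE^{1/2}.
\end{equation}
As $2b'>2$, interpolation with \eqref{crude} gives $c\in(0,\frac12)$ such that
\begin{equation}\label{L2}
\int_{B_3}(F^2+|Z|^2)\,d\mu\le CE^{1-c}.
\end{equation}

Next choose $a=0$, once with $q=b'$ and once with $q=p'$. Using \eqref{low} and
\eqref{high} respectively, we obtain
\begin{equation}\label{traces}
\int_\Sigma g\,|\bar Z|^{b'}d\sigma\le CE^{\frac{1+b'}2},\qquad
\int_\Sigma g\,(|\bar Z|+g)^{p'}d\sigma\le C(L)E^{1/2}.
\end{equation}

\textbf{Step 3, Reilly's formula on both sides.} Let $Y=DZ-FZ$. Bochner's formula
gives $\dv Y=|D|^2+\Ric(Z,Z)-F^2$. Put
$\mathrm{II}(X,X')=\langle\nabla_X\nu,X'\rangle$, $H=\tr\mathrm{II}$ and
$F_\nu^\pm=\langle Z^\pm,\nu\rangle$. Then
\[
\langle Y^\pm,\nu\rangle=\langle\nS F,\nS F^\pm_\nu\rangle-\mathrm{II}(\nS F,\nS F)
-F_\nu^\pm\Delta_\Sigma F-H(F_\nu^\pm)^2 .
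\]
The term containing $\mathrm{II}$ is the same on both sides, so
\[
\langle Y^--Y^+,\nu\rangle=\langle\nS F,\nS g\rangle-g\,\Delta_\Sigma F
-2Hg\langle\bar Z,\nu\rangle .
\]
Here $\Delta_\Sigma F$ is computed away from the crossings. In \eqref{local} we have
$a_i\le0$ on the $i$-th sheet, so the distributional Laplacian of $F\circ\iota$ has a
nonpositive singular part. Consequently
$-\int g\,\Delta_\Sigma F\,d\sigma\le\int\langle\nS g,\nS F\rangle d\sigma$. Now
\eqref{div} with $\psi=\varphi^2$, together with \eqref{crude} and \eqref{L2}, yields
\begin{equation}\label{reilly}
E\le CE^{1-c}+2\int_\Sigma\big(|\nS g|+|H|g\big)|\bar Z|\,d\sigma .
\end{equation}
We have
\[
|\nS g|+|H|g\le bA\zeta^{b-1}f^p+p\,\zeta^bf^{p-1}\big(|\nS f|+|H|f\big).
\]
By H\"older's inequality and \eqref{traces}, the integral in \eqref{reilly} is at most
\[
bA\Big(\int_\Sigma g|\bar Z|^{b'}d\sigma\Big)^{\frac1{b'}}
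+p\epsilon\Big(\int_\Sigma g|\bar Z|^{p'}d\sigma\Big)^{\frac1{p'}}
\le C(A)E^{1-\frac1{2b}}+C(L)\epsilon E^{\frac12}.
\]
It follows that $E^{1/2}\le C(A)+C(L)\epsilon$. With \eqref{traces}, this proves
\eqref{pot1}.

Finally, the tensor $T=\nabla^2u-I$ is traceless and $\dv T=\Ric(\nabla u,\cdot)$.
Taking $Y=TZ$ and $\psi=\varphi$ in \eqref{div} gives
\[
\int_\Sigma g\,T(\nu,\nu)\,d\sigma
=\int_M\Big(\varphi\langle T,D\rangle+\varphi\Ric(\nabla u,Z)+T(\nabla\varphi,Z)\Big)d\mu .
\]
Since $T(\nu,\nu)=n-\tr_\Sigma\nabla^2u$, the Cauchy--Schwarz inequality and
\eqref{crude} prove \eqref{pot2}.
\end{proof}

The next lemma is essentially contained in \cite{CC}. We include the argument because
we also need the Ricci term. The symbol $\Psi$ denotes positive quantities that depend
only on $n,v,\delta$ and tend to $0$ with $\delta$.

\begin{lemma}\label{cone}
Let $\delta$ be small, $\kappa\le\delta$ and
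$\mathcal R(z,10)-\mathcal R(z,11)\le\delta$. Put $\rho=d(z,\cdot)$ and $B_r=B(z,r)$.
There is a smooth $u$ on $B_4$ with $\Delta u=n+1$ such that
\[
|u-\tfrac12\rho^2|\le\Psi,\qquad|\nabla u|^2\le2u+\Psi,\qquad
\int_{B_3}\big(|\nabla^2u-I|^2+\Ric_+(\nabla u,\nabla u)\big)d\mu\le\Psi .
\]
\end{lemma}

\begin{proof}
By Laplacian comparison, $\omega=(n+1+\Psi)\mu-\Delta(\rho^2/2)$ is a nonnegative
measure on $B_{12}$. Testing it with $\min\{1,(11-\rho)_+\}$ gives
\[
\omega(B_{10})\le(n+2)\int_{10}^{11}\mu(B_s)\,ds-\big[s\,\mu(B_s)\big]_{10}^{11}+\Psi
\le\Psi ,
\]
because on $[10,11]$ the function $\mu(B_s)$ is within $\Psi$ of a multiple of
$s^{n+1}$. For the same reason $\mu(B_{11}\setminus B_{10})\ge c$, so (F2) gives a
Sobolev inequality on $H_0^1(B_{10})$.

Solve $\Delta u=n+1$ with $u-50\in H_0^1(B_{10})$. Moser iteration gives $|u|\le C$,
and the gradient estimate of \cite{CY} gives $|\nabla u|\le C$ on $B_9$. The function
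$w=\rho^2/2-u\in H_0^1(B_{10})$ is bounded, and $\Delta w$ has total variation at most
$\Psi$. Hence $\int(|\nabla w|^2+w^2)d\mu\le\Psi$. Since $|\nabla w|\le C$ on $B_9$, it
follows that $|w|\le\Psi$ on $B_8$.

The function $P=|\nabla u|^2-2u$ therefore satisfies $\int_{B_8}|P|\,d\mu\le\Psi$, and
on $B_8$
\[
\tfrac12\Delta P=|\nabla^2u-I|^2+\Ric(\nabla u,\nabla u)\ge-\Psi .
\]
The mean value inequality gives $P\le\Psi$ on $B_4$. Integrating the identity against
the function in (F4) gives the last assertion.
\end{proof}

\begin{lemma}\label{mono}
Let $0<t\le1/10$, and let $u$ be smooth on $B_4=B(z,4)$ with
$|u-\rho^2/2|\le t^2/4$ and $|\nabla u|^2\le2u+t^2/2$. There is
$\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $|\nabla\zeta|\le A(n,t)$ such that
every pair satisfies
\begin{multline*}
V(B_t)\le C_1\Big(t^nV(B_1)+\int_{\Sigma\cap B_1}\big(|\nS f^p|+|H|f^p\big)d\sigma\\
+\Big|\int_\Sigma\zeta^bf^p\,(\tr_\Sigma\nabla^2u-n)\,d\sigma\Big|\Big),
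\end{multline*}
where $C_1$ depends only on $n$.
\end{lemma}

\begin{proof}
Put $s=2u+t^2$. Then $\rho^2+t^2/2\le s\le\rho^2+3t^2/2$ and
$|\nabla u|^2\le s-t^2/2$. Fix a smooth nonincreasing $\beta$ with $\beta=1$ on
$(-\infty,\frac14]$ and $\beta=0$ on $[\frac12,\infty)$, and define
\[
\zeta=\Big(\frac{t^2}{2s}\Big)^{\frac n{2b}}\beta(s),\qquad\xi(s)=\zeta^b .
\]
On the support of $\zeta$ we have $|\nabla u|\le1$. Since $\xi'\le0$,
\begin{align*}
\dv_\Sigma(\xi\nabla u)-\xi\,(\tr_\Sigma\nabla^2u-n)
&=n\xi+2\xi'|\nS u|^2\ge n\xi+2\xi'\,(s-t^2/2)\\
&\ge\frac{nt^2}{2s}\,\xi-Ct^n1_{B_1}\ge c\,1_{B_t}-Ct^n1_{B_1},
\end{align*}
with $c,C$ depending only on $n$. Multiply by $f^p$ and apply the divergence theorem on
$\Sigma$.
\end{proof}

Lemmas \ref{pot}--\ref{mono} give decay of $V$ at one scale, provided that $V$ already
decays at all smaller scales. We organize the resulting induction with the following
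scale invariant notions.

\begin{definition}
Let $\vartheta\in(0,1/2000]$ and $K\ge1$ be parameters, let $0<\eta\le1$, and let
$B=B(x,r)$.
\begin{enumerate}
\item[(i)] $B$ is \emph{$\eta$-good} for a pair if $r^pW(\frac1{10}B)\le\eta V(B)$.
\item[(ii)] $B$ is \emph{$\eta$-regular} if
$V(\vartheta B)\le\vartheta^{n-\alpha}V(B)$ for every pair for which $B$ is $\eta$-good.
\item[(iii)] $B$ is \emph{$\eta$-controlled} if, for each $y\in\frac1{50}B$, all but at
most $K$ of the balls $B(y,\vartheta^kr)$, $k\ge1$, are $\eta$-regular.
\item[(iv)] $B$ is \emph{$\delta$-conical} if $\kappa r\le\delta$ and
$\mathcal R(z,\vartheta r)-\mathcal R(z,r)\le\delta$ for some $z\in\vartheta B$.
\end{enumerate}
\end{definition}

Properties (ii) and (iii) concern $M$ alone, and they persist when $\eta$ decreases.

\begin{lemma}\label{cut}
Let $B=B(x,100)$ be $\eta$-controlled, and let $\gamma,\tau\in(0,1]$. Suppose that a
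pair satisfies $V(B)\le1$ and $W(B(x,10))\le\gamma\eta$. Then there is a Lipschitz
$\chi:M\to[0,1]$ such that
\[
\int_M(1-\chi^p)\,dV\le\tau^p,\qquad\int_\Sigma|\nS\chi|f^pd\sigma\le2\tau^{p-1},
\]
and the measures $\tilde V,\tilde W$ of the pair $(\Sigma,\chi f)$ satisfy
\[
\tilde W(B(x,10))\le3^p\gamma,\qquad
\tilde V(B(y,s)\cap B(x,2))\le Ls^{n-\alpha}\quad\text{for all $y\in M$, $s>0$},
\]
with $L=L(n,\vartheta,K,\tau)$.
\end{lemma}

\begin{proof}
Choose $s_0\in(0,\tau)$, depending on the pair, such that $V(B(y,s))\le s^{n-\alpha}$
for all $y$ and all $s\le s_0$. Consider the balls that have center in $B(x,2)$, have
radius in $[s_0,\tau]$, and are not $\eta$-good. By Vitali's lemma there are finitely
many of them, $U_i$ with radii $s_i$, such that the balls $\frac1{10}U_i$ are disjoint
and the balls $\frac12U_i$ cover all the centers. Then
\[
\sum_is_i^{-p}V(U_i)\le\eta^{-1}W(B(x,10))\le\gamma .
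\]
Let $\chi_i:M\to[0,1]$ be $(2/s_i)$-Lipschitz, equal to $0$ on $\frac12U_i$ and to $1$
outside $U_i$. Put $\chi=\min_i\chi_i$, or $\chi=1$ if the family is empty. Since
$|\nS\chi|\le\max_i2s_i^{-1}1_{U_i}$ almost everywhere on $\Sigma$, the first three
inequalities follow.

Let $y\in B(x,2)$ with $\chi(y)>0$. Then $B(y,s)$ is $\eta$-good for all
$s\in[s_0,\tau]$. For $k\ge1$ put $r_k=100\vartheta^k$ and
$\Phi_k=r_k^{\alpha-n}V(B(y,r_k))$. We have $\Phi_k\le(\vartheta\tau)^{-n}$ if
$r_k\ge\vartheta\tau$, and $\Phi_k\le1$ if $r_k\le s_0$. If $s_0\le r_k\le\tau$, then
$\Phi_{k+1}\le\Phi_k$ with at most $K$ exceptions, and
$\Phi_{k+1}\le\vartheta^{-n}\Phi_k$ in all cases. Hence
$\Phi_k\le\vartheta^{-nK}(\vartheta\tau)^{-n}$ for every $k$. A ball of radius $s$
that meets $B(x,2)\cap\{\chi>0\}$ lies in $B(y,2s)$ for such a point $y$, which proves
the last inequality.
\end{proof}

\begin{lemma}\label{step}
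There are $\vartheta,\eta_0,\gamma_0\in(0,1]$ and $0<\delta_1\le\delta_0\le1$,
depending only on $n,p,v$, such that the following holds with $K=1+1/\delta_0$ and any
$\eta\le\eta_0$.
\begin{enumerate}
\item[(a)] An $\eta$-controlled, $\delta_1$-conical ball is $\eta$-regular.
\item[(b)] An $\eta$-controlled, $\delta_0$-conical ball is $\gamma_0\eta$-regular.
\item[(c)] In a bounded subset of $M$, all sufficiently small balls are
$\eta_0$-regular.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be $\eta$-controlled and $\delta$-conical, with associated point $z$. Suppose
that $B$ is $\gamma\eta$-good for a pair with $V(B)>0$, where $\gamma\le1$. Rescale the
metric and $f$ so that $B=B(x,100)$ and $V(B)=1$. Put $t=200\vartheta$, so that
$\vartheta B\subset B(z,t)$ and $B(z,1)\subset B(x,2)$.

Take $u$ from Lemma \ref{cone}. If $\delta$ is so small that $\Psi\le t^2/4$, take
$\zeta$ from Lemma \ref{mono}. Take $\chi$ from Lemma \ref{cut}. By H\"older's
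inequality,
\[
\int_{\Sigma\cap B(z,1)}\big(|\nS(\chi f)^p|+|H|(\chi f)^p\big)d\sigma
\le p\eta^{1/p}+2p\tau^{p-1}.
\]
Apply Lemma \ref{mono} to $\chi f$, and estimate its last term by \eqref{pot2} with
$\epsilon=3\gamma^{1/p}$. We obtain
\begin{equation}\label{onestep}
V(\vartheta B)\le C_1t^n+\big[\tau^p+pC_1(\eta^{1/p}+2\tau^{p-1})\big]
+(C_2+C_3\gamma^{1/p})\Psi^{1/2},
\end{equation}
where $C_2=C_2(\vartheta)$ and $C_3=C_3(\vartheta,K,\tau)\ge1$. Note that $C_2$ does not
depend on $K$.

We choose the constants in the following order. Take $\vartheta$ with
$C_1t^n\le\frac13\vartheta^{n-\alpha}$. Take $\tau$ and $\eta_0$ so that the square
bracket is at most $\frac13\vartheta^{n-\alpha}$. Take $\delta_0$ so that
$\Psi\le t^2/4$ and $(C_2+1)\Psi^{1/2}\le\frac13\vartheta^{n-\alpha}$ for
$\delta\le\delta_0$. This fixes $K$, and hence $C_3$. Then (b) holds with
$\gamma_0=C_3^{-p}$. Finally take $\delta_1\le\delta_0$ with
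$(C_2+C_3)\Psi^{1/2}\le\frac13\vartheta^{n-\alpha}$ for $\delta=\delta_1$. Then
\eqref{onestep} with $\gamma=1$ gives (a).

For (c), rescale in the same way and apply Lemma \ref{mono} to $f$ itself, with $z=x$
and $u=\rho^2/2$. For small balls in a bounded set this function is smooth, and
$|\nabla^2u-I|$ tends uniformly to $0$ with the original radius.
\end{proof}

The constants of Lemma \ref{step} are fixed from now on. Part (b) loses a factor in
$\eta$, whereas part (a) does not. The next proof uses (b) only a bounded number of
times.

\begin{lemma}\label{ind}
Let $\kappa=1$. There is $\eta_*=\eta_*(n,p,v)>0$ such that every ball of radius at
most $\delta_1$ is $\eta_*$-controlled.
\end{lemma}

\begin{proof}
All balls in this proof have radius at most $\delta_1$. By (F1),
\begin{equation}\label{count}
\text{at most $1/\delta_0$ of the balls $B(y,\vartheta^kr)$, $k\ge1$, are not
$\delta_0$-conical.}
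\end{equation}
For a ball $B$ of radius $r$, put $\ell(B)=\inf_{z\in B}\mathcal R(z,r)$. If
$B'\subset B$ has smaller radius, then $\ell(B')\ge\ell(B)$. Let
$\lambda_i=1-(i-1)\delta_1$ and $\eta_i=\gamma_0^i\eta_0$. We prove by induction:
\begin{itemize}
\item[$(P_i)$] every $\delta_0$-conical ball with $\ell(B)\ge\lambda_i$ is
$\eta_i$-regular.
\end{itemize}
Statement $(P_0)$ is vacuous. Assume $(P_i)$. Call $B$ \emph{pinched} if
$\ell(B)\ge\lambda_{i+1}$ and $\ell(\vartheta B)<\lambda_i$. A pinched ball is
$\delta_1$-conical.

\emph{Claim.} Let $B$ have radius $r$ and $\ell(B)\ge\lambda_{i+1}$. If all pinched
balls in $B$ of radius at most $\vartheta r$ are $\eta_i$-regular, then $B$ is
$\eta_i$-controlled.

To see this, let $y\in\frac1{50}B$ and $U_k=B(y,\vartheta^kr)$, $k\ge1$. The numbers
$\ell(U_k)$ are nondecreasing and at least $\lambda_{i+1}$. If
$\ell(U_{k+1})<\lambda_i$, then $U_k$ is pinched, hence $\eta_i$-regular. At most one
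$k$ satisfies $\ell(U_k)<\lambda_i\le\ell(U_{k+1})$. For all other $k$ we have
$\ell(U_k)\ge\lambda_i$, and by $(P_i)$ and \eqref{count} these balls are
$\eta_i$-regular with at most $1/\delta_0$ exceptions. This proves the claim.

Suppose that a pinched ball is not $\eta_i$-regular. By the claim and Lemma
\ref{step}(a), it contains another such ball whose radius is at most $\vartheta$ times
its own. Iterating contradicts Lemma \ref{step}(c). So all pinched balls are
$\eta_i$-regular. By the claim, every ball with $\ell(B)\ge\lambda_{i+1}$ is
$\eta_i$-controlled, and Lemma \ref{step}(b) gives $(P_{i+1})$.

Take the first $i$ with $\lambda_i\le0$ and put $\eta_*=\eta_i$. The lemma follows from
$(P_i)$ and \eqref{count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} \textbf{(I)}]
If \eqref{hyp} holds with $\kappa=0$, it holds with every $\kappa>0$ and the same $v$.
By scaling and letting $\kappa\to0$, it therefore suffices to treat $\kappa=1$. We may
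also assume $f\ge0$ and $f\not\equiv0$. We first show that
\begin{equation}\label{FK}
r\le\delta_1\ \text{ and }\ r^pW(M)\le\eta_*V(M)
\quad\Longrightarrow\quad\sigma(\{f>0\})\ge cr^n .
\end{equation}
Rescale so that $r=100$. Then $\kappa\le1/100$ and $W(M)\le\eta_*V(M)$. Put
\[
N(x)=V(B(x,100))+\eta_*^{-1}W(B(x,10)).
\]
By Fubini's theorem, $\int N\,d\mu\le CV(M)$ and
$\int V(B(x,\frac12))\,d\mu(x)\ge cV(M)$. So some $x$ satisfies
$V(B(x,\frac12))\ge c_0N(x)>0$, with $c_0=c_0(n,v)$. Normalize $f$ so that $N(x)=1$.

By Lemma \ref{ind}, we may apply Lemma \ref{cut} with $\eta=\eta_*$, $\gamma=1$ and
$\tau^p=c_0/2$. Apply Lemma \ref{pot} to $\chi f$, with $z=x$, $\epsilon=A=3$ and
$\zeta=1$ on $B(x,\frac12)$. The function $g=\zeta^b(\chi f)^p$ satisfies
\[
\int_\Sigma g\,d\sigma\ge\frac{c_0}2,\qquad\int_\Sigma g^{1+p'}d\sigma\le C .
\]
H\"older's inequality gives $\sigma(\{f>0\})\ge c$, which proves \eqref{FK}.

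Return to $\kappa=1$, and denote by $e(f)$ the integral on the right of \eqref{MS}.
For the largest $r$ allowed in \eqref{FK} we have $V(M)\le Cr^p(W(M)+V(M))$. Hence
\begin{equation}\label{FK2}
\int_\Sigma f^pd\sigma\le C\,\sigma(\{f>0\})^{p/n}\,e(f).
\end{equation}

We finish by the truncation argument of \cite{BCLS}. For $k\in\mathbb Z$ put
$f_k=\min\{(f-2^k)_+,2^k\}$ and $m_k=\sigma(\{f>2^k\})$. Since $\sum_kf_k=f$ and the
gradients of the $f_k$ are carried by disjoint sets, $\sum_ke(f_k)\le e(f)$. Let
$p^*=np/(n-p)$, so that $p^*-p=pp^*/n$. Applying \eqref{FK2} to $f_k$ gives
\[
2^{kp^*}m_{k+1}\le C\big(2^{kp^*}m_k\big)^{p/n}e(f_k).
\]
The finite sum $S=\sum_k2^{kp^*}m_k$ therefore satisfies $S\le CS^{p/n}e(f)$. As $S$ is
comparable to $\int f^{p^*}d\sigma$, this is \eqref{MS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} \textbf{(II)}]
Choose $p$ so close to $1$ that $\alpha\le\varepsilon$. Condition \eqref{hyp} persists
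when $\kappa$ is increased to $1/R$, so we may assume $\kappa=R=1$. By properness there
is a pair with $f=1$ on $\Sigma\cap B(x,\frac12)$. Let
$r_0=\min\{\frac12,\delta_1,\eta_*^{1/p}\}$. All the balls $B(x,\vartheta^kr_0)$,
$k\ge1$, are $\eta_*$-good. By Lemma \ref{ind}, all but at most $K$ of them are
$\eta_*$-regular. Hence
\[
V(B(x,\vartheta^kr_0))\le\vartheta^{(k-K-1)(n-\alpha)}V(B(x,r_0))
\]
for every $k\ge1$, and the assertion follows.
\end{proof}

\begin{remark}\label{where}
The assumption $p>1$ is used twice. The exponent $q=p'$ in \eqref{test} must be finite,
and the error $\tau^{p-1}$ in Lemma \ref{cut} must be small.
\end{remark}

\section{Counterexamples}

\begin{proof}[Proof of Theorem \ref{sharp} \textbf{(A)}]
We test \eqref{MS} on a hypersurface of prescribed mean curvature, that is, a
$\mu$-bubble in Gromov's terminology. Fix $o\in M$ and $R>0$, and write $B_r=B(o,r)$
and $\Lambda=(n+2)/R$. Let $h$ be smooth with $|h|\le\Lambda$, $h=\Lambda$ on $B_R$,
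and $h=-\Lambda$ outside $B_{2R}$. Among sets of finite volume, minimize
\[
J(\Omega)=\operatorname{Per}(\Omega)-\int_\Omega h\,d\mu .
\]
Since $h+\Lambda$ has compact support, a minimizer $\Omega$ exists by local compactness
in $BV$ and Fatou's lemma. The Bishop--Gromov inequality gives
$\operatorname{Per}(B_R)\le(n+1)\mu(B_R)/R$, so $J(\Omega)\le J(B_R)<0$. Thus
$\mu(\Omega)>0$. By the theorem of Calabi and Yau, $M$ has infinite volume, and hence
\begin{equation}\label{per}
0<\operatorname{Per}(\Omega)\le\Lambda\,\mu(B_{2R}).
\end{equation}

By the regularity theory for almost minimizers of perimeter \cite{Ma}, the boundary of
$\Omega$ is the union of a smooth embedded hypersurface $\Sigma$, on which $|H|=|h|$,
and a closed set of Hausdorff dimension at most $n-7$. Moreover
$\sigma(\Sigma)=\operatorname{Per}(\Omega)$, and the ratios
$s^{-n}\sigma(\Sigma\cap B(y,s))$ are locally bounded.

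Since $p<7$, each compact part of the singular set can be covered by finitely many
balls with $\sum_is_i^{n-p}$ arbitrarily small. Cut off first at infinity, using
$\sigma(\Sigma)<\infty$, and then on these balls. This produces compactly supported
Lipschitz functions $0\le f_k\le1$ on $\Sigma$ with $f_k\to1$ almost everywhere and
$\int|\nS f_k|^pd\sigma\to0$. Now \eqref{MS} gives
\[
\sigma(\Sigma)^{1-p/n}\le C\Lambda^p\sigma(\Sigma),
\]
that is, $\sigma(\Sigma)\ge cR^n$. By \eqref{per}, $\mu(B_{2R})\ge cR^{n+1}$, where
$c$ depends only on $n$, $p$ and the constant in \eqref{MS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp} \textbf{(B)}]
The Eguchi--Hanson metric \cite{EH} on $T^*S^2$ is complete and Ricci-flat, has
Euclidean volume growth, and makes the zero section totally geodesic. Take
\[
\Sigma=S^2\times\mathbb R^{n-2}\subset T^*S^2\times\mathbb R^{n-2}.
\]
If $n=2$, then $f=1$ violates \eqref{MS}. If $n>2$, take $f(x,y)=(1-|y|/R)_+$. The left
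side of \eqref{MS} is a constant multiple of $R^{n-2-p+2p/n}$, and the right side is a
constant multiple of $R^{n-2-p}$. So the inequality fails as $R\to\infty$.
\end{proof}

\end{document}
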